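# Particle gradient flows in continuum: global convergence through sparse measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convex problems over non-negative measures are often solved by moving and reweighting particles along a gradient. This is how wide two-layer neural networks are trained. Chizat and Bach proved that if the mean-field flow starts with full support and converges, then its limit is a global minimiser. We settle whether the convergence hypothesis can be removed for coercive objectives with finitely many observations. It can when the model is built from piecewise polynomial, restricted analytic and exponential functions. The proof uses sparse measures to obtain a Łojasiewicz inequality which does not depend on the number of particles. It follows that sufficiently wide finite networks converge exactly to a global minimiser with high probability. For features which are merely $C^\infty$, we show by a counterexample that the hypothesis cannot be removed. We also treat Gaussian mixtures and margin maximisation.

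## 1. Introduction

Sparse deconvolution, mixture estimation and the training of two-layer networks all lead to problems of the form
$$\min_{\mu\ge 0}\ \ell(\mu):=R(A\mu),\qquad (A\mu)_i=\int_K a_i\,d\mu,\quad i=1,\dots,m, \tag{1}$$
where $R$ is convex and $\mu$ is a measure on a manifold $K$. The gradient of $\ell$ at $\mu$ is the function $V_\mu=\sum_i\partial_iR(A\mu)\,a_i$.

A standard method writes $\mu$ as a sum of point masses and runs gradient descent on their positions and weights. In continuous time this is the Wasserstein–Fisher–Rao flow
$$\partial_t\mu_t=\operatorname{div}(\mu_t\nabla V_{\mu_t})-\alpha V_{\mu_t}\mu_t,\qquad \alpha>0. \tag{2}$$
Although (1) is convex, (2) typically has many stationary points which are not optimal.

Chizat and Bach [5] showed that a trajectory starting with full support cannot *converge* to such a point. They had to assume convergence, since no suitable Łojasiewicz inequality was available. Hypotheses of this kind recur in [2], for birth–death dynamics [16], for Gaussian mixtures [19], and for the implicit bias of wide networks [6]. Wojtowytsch [18] weakens the hypothesis to convergence of the potential.

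Unconditional results are known when noise or fresh particles are added [14, 17]. Chizat [4] obtains one when the minimiser is non-degenerate and transport is slow enough compared with reweighting. Łojasiewicz inequalities in metric spaces are studied in [9], and Isobe [10] uses one to obtain convergence to a critical point in a continuous model of deep learning. For certified computation of Gaussian mixture estimators, see [8]. To our knowledge, it has remained open whether (2) itself minimises $\ell$.

Our starting point is the analysis of the ML-EM algorithm by Pouchol and Verdier [15]. They keep the unknown continuous and the data finite. The problem then lives on a finite-dimensional cone, is governed by a dual certificate $A^*\lambda$, and has sparse solutions. We apply this viewpoint to every measure, optimal or not, and regard the dissipation of the flow as one more measurement. Any measure then has a surrogate with $m+2$ atoms and the same mass, objective and dissipation.

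Our results are the following. The word *tame* is defined in Section 2.1.

- **Gradient inequality.** Tame problems satisfy a Łojasiewicz inequality on all measures of bounded mass (Proposition 3.3).
- **Global convergence.** If the problem is also coercive, the flow converges to a minimiser from every initial measure of full support, for every $\alpha$, with error $o(1/t)$. Without coercivity, the only alternative is that the mass tends to infinity (Theorem 4.1).
- **Finite width.** With $N$ random particles, the limit is an exact minimiser with probability at least $1-Ce^{-cN}$. No non-degeneracy is needed, and the same holds for gradient descent with a fixed step (Theorems 4.2 and 4.3).
- **Mixtures and margins.** We remove the convergence hypothesis for the flow of [19] (Theorem 4.4). We remove those of [6] for the exponential loss and generic data, once the training loss is below one (Theorem 4.6).
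- **Necessity of tameness.** There is a coercive $C^\infty$ problem on which a flow with full support never approaches the minimum (Theorem 5.1).

**Outline of the paper.** Section 2 sets up the model and the flow. Section 3 concerns the functional and Section 4 the dynamics. The counterexample is built in Section 5, and Section 6 lists what remains open.

## 2. Objective and gradient flow in continuum

### 2.1. Mathematical background

**Measures.** Throughout, $K$ is a compact real-analytic submanifold of a Euclidean space, without boundary and possibly disconnected. Gradients on $K$ refer to the induced metric. The cone $\mathcal M_+$ of finite non-negative measures on $K$ carries the weak-$*$ topology, which is metrisable on this cone. We write $\langle\mu,\psi\rangle=\int\psi\,d\mu$.

**Tame functions.** A set or function is *tame* if it is definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [7]. The class contains semialgebraic functions, $\exp$, $\log$ and all analytic functions on $K$. It is stable under algebraic operations, composition, differentiation and projection.

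We use the following standard facts [7].

- A tame family of non-empty sets has a tame selection.
- A tame map on an open set is $C^1$ on a dense open subset.
- A tame set with empty interior is Lebesgue-null.
- A tame $C^1$ function has finitely many critical values.

Call $\varphi:[0,\rho)\to[0,\infty)$ *desingularising* if it is continuous and concave, $\varphi(0)=0$, and it is $C^1$ with $\varphi'>0$ on $(0,\rho)$.

**Theorem 2.1** (Kurdyka [12]). *Let $F>0$ be a tame $C^1$ function on a bounded open subset of $\mathbb R^n$. There are $\rho>0$ and a desingularising $\varphi$ such that $\varphi'(F)\,|\nabla F|\ge1$ wherever $F<\rho$.*

Concavity is not stated in [12]. However, $\varphi'$ is tame and hence monotone near $0$, and if it increases we may replace $\varphi$ by a linear function.

### 2.2. Model

Except in Section 5, we make two assumptions.

**(H1)** The map $a=(a_1,\dots,a_m):K\to\mathbb R^m$ is tame and $C^1$, with Lipschitz gradient.

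**(H2)** The function $R$ is convex, tame and $C^1$, with locally Lipschitz gradient, on an open convex set $\Omega\subset\mathbb R^m$. It tends to $+\infty$ at every point of $\partial\Omega$ and equals $+\infty$ outside $\Omega$.

For $\mu\in\operatorname{dom}\ell=\{\ell<\infty\}$, set
$$\lambda(\mu)=\nabla R(A\mu),\qquad V_\mu=A^*\lambda(\mu)=\sum_i\lambda_i(\mu)a_i,\qquad I(\mu)=\int_K\big(\alpha V_\mu^2+|\nabla V_\mu|^2\big)d\mu .$$
We call $I$ the *dissipation*. The set $\operatorname{dom}\ell$ is open, and $\ell$, $\lambda$, $I$ are continuous on it.

When $\mu(K)$ and $\ell(\mu)$ are bounded above, $A\mu$ stays in a compact subset of $\Omega$. On such a set $\nabla R$ is bounded and Lipschitz.

We say that $\ell$ is *coercive* if the mass is bounded on each sublevel set. A coercive $\ell$ is bounded below.

**Two-layer networks.** Let $\sigma(w,\xi)$ be positively 2-homogeneous in $w\in\mathbb R^p$. Examples satisfying (H1) are $(w\cdot\xi)_+^2$ and $|w|^2\tanh(w\cdot\xi/|w|)$. Consider the network
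$$\xi\mapsto\frac1N\sum_{j=1}^N\epsilon_j\,\sigma(w_j,\xi),$$
with fixed signs $\epsilon_j$ and training inputs $\xi_i$. It corresponds to
$$K=S^{p-1}\times\{\pm1\},\qquad a_i(x,\epsilon)=\epsilon\,\sigma(x,\xi_i),\qquad \mu=\frac1N\sum_j|w_j|^2\delta_{(w_j/|w_j|,\,\epsilon_j)}.$$
Weight decay is a multiple of $\mu(K)$, which we include by adding the feature $1$. With any positive weight decay, the square and logistic losses give coercive problems. The training dynamics $\dot w_j=-N\nabla_{w_j}\ell$ is (2) with $\alpha=4$.

**Inverse problems.** Least squares with a mass penalty is coercive. So is the Poisson functional $\mu(K)-\sum_iy_i\log\langle\mu,a_i\rangle$ of [15].

### 2.3. The flow

Given $\mu_0\in\operatorname{dom}\ell$, we define the solution of (2) by characteristics. With $\lambda_t=\lambda(\mu_t)$ and $V_t=V_{\mu_t}$,
$$\dot X_t=-\nabla V_t(X_t),\qquad \dot g_t=-\alpha V_t(X_t)\,g_t,\qquad \mu_t=(X_t)_\#(g_t\mu_0), \tag{3}$$
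where $X_0=\mathrm{id}$ and $g_0=1$. We write $M_t=\mu_t(K)$.

**Lemma 2.2.** *If $\ell$ is bounded below, or if $\nabla R$ is bounded, then (3) has a unique global solution. Each $X_t$ is a homeomorphism of $K$, and $g_t>0$. Moreover, for $\psi\in C^1(K)$,*
$$\frac{d}{dt}\ell(\mu_t)=-I(\mu_t),\qquad \Big|\frac d{dt}\sqrt{M_t}\Big|\le\frac{\sqrt\alpha}2\sqrt{I(\mu_t)},\qquad \Big|\frac d{dt}\langle\mu_t,\psi\rangle\Big|\le C_\psi\sqrt{M_t\,I(\mu_t)}. \tag{4}$$

*Proof.* Extend $a$ and $\nabla a$ to bounded Lipschitz maps on the ambient space. Then (3) is a locally Lipschitz differential equation for $(X,g)$ in a Banach space of continuous maps on $K$, so it has a unique maximal solution. The map $X_t$ is the flow of a Lipschitz vector field tangent to $K$, and $g_t$ is an exponential.

Differentiating gives
$$\frac d{dt}\langle\mu_t,\psi\rangle=-\int_K(\alpha V_t\psi+\nabla V_t\cdot\nabla\psi)\,d\mu_t .$$
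The chain rule and the Cauchy–Schwarz inequality now give (4).

If $\ell$ is bounded below, then $I(\mu_t)$ is integrable. Hence $M_t$, and therefore $\lambda_t$, is bounded on bounded time intervals, and $A\mu_t$ stays in a compact subset of $\Omega$ on them. The same is immediate if $\nabla R$ is bounded. The solution is thus global. ∎

Tameness was not used in this lemma.

## 3. Properties of the functional

### 3.1. Optimality conditions

As in [15], optimality is certified by two conditions on $V_\mu$.

**Lemma 3.1.** *If $I(\mu)=0$ and $V_\mu\ge0$ on $K$, then $\mu$ minimises $\ell$.*

*Proof.* The first condition gives $\langle\mu,V_\mu\rangle=0$. By convexity, $\ell(\nu)\ge\ell(\mu)+\langle\nu-\mu,V_\mu\rangle\ge\ell(\mu)$ for all $\nu\in\mathcal M_+$. ∎

### 3.2. Sparse surrogates and the gradient inequality

**Lemma 3.2.** *For each $\mu\in\operatorname{dom}\ell$ there is a sum $\mu'$ of at most $m+2$ point masses such that*
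$$\mu'(K)=\mu(K),\qquad A\mu'=A\mu,\qquad I(\mu')=I(\mu).$$

*Proof.* We may assume $\mu\neq0$. Freeze $V=V_\mu$ and consider the continuous map
$$b=(a,\ \alpha V^2+|\nabla V|^2):K\to\mathbb R^{m+1}.$$
The mean of $b$ under $\mu/\mu(K)$ lies in the convex hull of the compact set $b(K)$. By Carathéodory's theorem it is a convex combination of $m+2$ points of $b(K)$. This gives a measure $\mu'$ with the same mass and the same integral of $b$.

In particular $A\mu'=A\mu$, so $V_{\mu'}=V$. The last coordinate of $b$ then gives $I(\mu')=I(\mu)$. ∎

The flows started from $\mu$ and $\mu'$ may be very different. We use the surrogate only to transfer an inequality between $\ell$ and $I$.

**Proposition 3.3.** *For all $M>0$ and $c\in\mathbb R$, there are $\rho>0$ and a desingularising $\varphi$ such that*
$$\varphi'\big(\ell(\mu)-c\big)\sqrt{I(\mu)}\ge1\qquad\text{whenever }\ \mu(K)\le M\ \text{ and }\ c<\ell(\mu)<c+\rho. \tag{5}$$

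*Proof.* By Lemma 3.2 it suffices to consider $\mu=\sum_{j=1}^{m+2}r_j^2\delta_{x_j}$.

Cover $K$ by the images of finitely many charts $\pi$. We take each to be defined on an open ball and analytic near its closure, so that it is tame with bounded derivative. For each choice of charts $\pi_1,\dots,\pi_{m+2}$, put
$$F(r,u)=R\Big(\sum_jr_j^2\,a(\pi_j(u_j))\Big)-c .$$
This is a tame $C^1$ function on the bounded open set where $|r|^2<M+1$ and $0<F<\infty$. With $x_j=\pi_j(u_j)$,
$$\partial_{r_j}F=2r_jV_\mu(x_j),\qquad |\nabla_{u_j}F|\le Cr_j^2|\nabla V_\mu(x_j)|.$$
Hence $|\nabla F|\le C_M\sqrt{I(\mu)}$.

Apply Theorem 2.1 to each of these finitely many functions. Take the smallest $\rho$, and let $\varphi$ be $C_M$ times the sum of the desingularising functions. ∎

## 4. Properties of the flow

### 4.1. Convergence and optimality

**Theorem 4.1.** *Assume that $\ell$ is bounded below, and let $\mu_0\in\operatorname{dom}\ell$. Either $M_t\to\infty$, or both of the following hold.*

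1. *The flow converges to a measure $\mu_\infty$ with $I(\mu_\infty)=0$. Moreover $\int_0^\infty\sqrt{I(\mu_t)}\,dt<\infty$ and $\ell(\mu_t)-\ell(\mu_\infty)=o(1/t)$.*
2. *If $\operatorname{supp}\mu_0=K$, then $\mu_\infty$ minimises $\ell$ over $\mathcal M_+$.*

*In particular, both conclusions hold whenever $\ell$ is coercive.*

*Proof.* Suppose that $\liminf\sqrt{M_t}<B<\infty$. Let $c=\lim\ell(\mu_t)$ and $e_t=\ell(\mu_t)-c$.

*Finite length.* This step is the classical argument of Łojasiewicz (see [1, 12]). If $e_T=0$ for some $T$, then (4) shows that $\mu_t$ is constant from $T$ on. Otherwise, take $\rho$ and $\varphi$ from Proposition 3.3 with $M=(B+1)^2$. Choose $T$ with
$$\sqrt{M_T}<B,\qquad e_T<\rho,\qquad \sqrt\alpha\,\varphi(e_T)<2.$$
For $t\ge T$, as long as $\sqrt{M_t}\le B+1$, we have
$$-\frac d{dt}\varphi(e_t)=\varphi'(e_t)I(\mu_t)\ge\sqrt{I(\mu_t)} .$$
By (4), $\sqrt{M_t}$ varies by less than $1$ during this time, so it never reaches $B+1$. Therefore the mass is bounded and $\int_T^\infty\sqrt{I(\mu_t)}\,dt\le\varphi(e_T)$.

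*Convergence.* By (4), $t\mapsto\langle\mu_t,\psi\rangle$ has finite variation for each $\psi\in C^1(K)$. Since the mass is bounded, $\mu_t$ has a weak-$*$ limit $\mu_\infty\in\operatorname{dom}\ell$. By continuity, $I(\mu_\infty)=0$. Taking $\psi=a_i$ and using the Lipschitz property of $\nabla R$, we also obtain
$$\int_0^\infty|\dot\lambda_t|\,dt<\infty. \tag{6}$$

*Rate.* Concavity gives $\varphi'(e)\le\varphi(e)/e$. If $e_t$ never vanishes, (5) yields
$$\frac d{dt}\frac1{e_t}=\frac{I(\mu_t)}{e_t^2}\ge\frac1{\varphi(e_t)^{2}}\longrightarrow\infty.$$
Thus $te_t\to0$.

*Optimality.* Assume $\operatorname{supp}\mu_0=K$. By Lemma 3.1 it suffices to exclude that $\min V_{\mu_\infty}=-3\delta<0$. In that case, use (6) to choose $T$ with
$$\|a\|_\infty\int_T^\infty|\dot\lambda_t|\,dt<\delta.$$
The open set $\{V_T<-2\delta\}$ is then non-empty. Its preimage $O$ under the homeomorphism $X_T$ is open and non-empty, so $\mu_0(O)>0$.

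Along any characteristic, for almost every $t$,
$$\frac d{dt}V_t(X_t)=-|\nabla V_t(X_t)|^2+\dot\lambda_t\cdot a(X_t)\le\|a\|_\infty|\dot\lambda_t| .$$
Hence $V_t(X_t)\le-\delta$ on $O$ for all $t\ge T$, and
$$M_t\ge e^{\alpha\delta(t-T)}\int_Og_T\,d\mu_0\longrightarrow\infty .$$
This contradicts the bound on the mass. ∎

The idea that mass must blow up where the limiting potential is negative comes from [5]. Estimate (6) replaces both the convergence hypothesis and the Sard-type hypothesis made there.

### 4.2. Case of finitely many particles

**Theorem 4.2.** *Let $\ell$ be coercive. The set $\mathcal G\subset\operatorname{dom}\ell$ of initial measures whose flow converges to a minimiser is weak-$*$ open. It contains every measure in $\operatorname{dom}\ell$ with full support.*

*Consequently, let $(g_j,x_j)$ be i.i.d. in $(0,\infty)\times K$, with $\mathbb Ee^{sg_1}<\infty$ for some $s>0$. Assume that $\mathbb E[g_1\delta_{x_1}]$ has full support and lies in $\operatorname{dom}\ell$. Then there are $C,c>0$ such that, for all $N$,*
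$$\mathbb P\Big(\frac1N\sum_{j=1}^Ng_j\delta_{x_j}\in\mathcal G\Big)\ge1-Ce^{-cN}. \tag{7}$$

This covers networks initialised with Gaussian weights and random signs.

*Proof.* Let $\ell^\star=\inf\ell$, and let $M$ bound the mass on $\{\ell\le\ell^\star+1\}$. Proposition 3.3 with $c=\ell^\star$ gives $\rho\in(0,1]$ such that $I>0$ on $\{\ell^\star<\ell<\ell^\star+\rho\}$. Every trajectory converges to a zero of $I$, so
$$\mathcal G=\bigcup_{T\ge0}\{\mu_0:\ \ell(\mu_T)<\ell^\star+\rho\}.$$

To prove openness, we check that $A\mu_T$ depends continuously on $\mu_0$. Let $\mu_0^n\to\mu_0$ in $\operatorname{dom}\ell$. By coercivity, all the vectors $A\mu^n_t$ and $A\mu_t$ lie in one compact subset of $\Omega$. Put $d_n(t)=|A\mu_t^n-A\mu_t|$. For $t\le T$, Gronwall's lemma applied to (3) gives
$$\|X^n_t-X_t\|_\infty+\|g_t^n-g_t\|_\infty\le C\int_0^td_n(s)\,ds.$$
It follows that
$$d_n(t)\le C\int_0^td_n(s)\,ds+\big|\langle\mu_0^n-\mu_0,\ g_t\,a\circ X_t\rangle\big| .$$
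The functions $g_t\,a\circ X_t$, $t\le T$, form a compact family, so the last term tends to zero uniformly in $t$. A second use of Gronwall's lemma gives $d_n(T)\to0$.

Measures of full support belong to $\mathcal G$ by Theorem 4.1. Thus $\mathcal G$ contains a neighbourhood of $\mathbb E[g_1\delta_{x_1}]$ defined by finitely many continuous test functions $\psi$. Chernoff's bound for the variables $g_j\psi(x_j)$ gives (7). ∎

### 4.3. Case of discrete time

Take $K=S^{p-1}\times\{\pm1\}$, $\alpha=4$ and $\Omega=\mathbb R^m$. Signs are fixed and omitted from the notation. Write $\tilde\psi(w)=|w|^2\psi(w/|w|)$. Gradient descent on the network is
$$W_{k+1}=W_k-\eta\nabla\tilde V_k(W_k),\qquad \mu_k=\Big(\frac{W_k}{|W_k|}\Big)_\#\big(|W_k|^2\mu_0\big),$$
where $V_k=V_{\mu_k}$ and $W_0(x)=x$.

**Theorem 4.3.** *Let $\ell$ be coercive and $B\in\mathbb R$. There is $\eta_0>0$ such that, for $0<\eta\le\eta_0$, the iterates converge from every $\mu_0\in\{\ell<B\}$. The set of such $\mu_0$ for which the limit is a minimiser is open and contains those of full support. In particular, (7) holds for gradient descent if $\ell(\mathbb E[g_1\delta_{x_1}])<B$.*

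*Proof.* The iteration is gradient descent in $L^2(\mu_0)$ for $E(W)=R(\int\tilde a(W)\,d\mu_0)$. We have
$$\|W_k\|^2=\mu_k(K),\qquad \|\nabla E(W_k)\|^2=I(\mu_k).$$
Since $\nabla\tilde a$ is globally Lipschitz and vanishes at $0$, the map $\nabla E$ is bounded and Lipschitz on balls, with constants independent of $\mu_0$. Coercivity and the descent lemma give, by induction and for small $\eta_0$,
$$\ell(\mu_{k+1})\le\ell(\mu_k)-\tfrac\eta2I(\mu_k).$$

Let $e_k=\ell(\mu_k)-\lim_j\ell(\mu_j)$. If some $e_k$ vanishes, the sequence is eventually constant. Otherwise, concavity and (5) give
$$\varphi(e_k)-\varphi(e_{k+1})\ge\tfrac\eta2\sqrt{I(\mu_k)}$$
for large $k$. In both cases $\sum\|W_{k+1}-W_k\|<\infty$. Hence $\mu_k$ converges to a zero of $I$, and $\sum|\lambda(\mu_{k+1})-\lambda(\mu_k)|<\infty$.

For small $\eta_0$, each map $\mathrm{id}-\eta\nabla\tilde V_k$ is a positively homogeneous homeomorphism of $\mathbb R^p$. Full support is therefore preserved. For a unit vector $x$ and $v=V_k(x)$,
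$$x-\eta\nabla\tilde V_k(x)=(1-2\eta v)\big(x-\eta'\nabla V_k(x)\big),\qquad \eta'=\frac{\eta}{1-2\eta v}.$$
The function $\tilde V_k-v|\cdot|^2$ vanishes at $x$, and its gradient there is the tangent vector $\nabla V_k(x)$. By the descent lemma it is non-positive at $x-\eta'\nabla V_k(x)$, again for small $\eta_0$.

So the new direction $x^+$ satisfies $V_k(x^+)\le V_k(x)$, and the weight is multiplied by at least $(1-2\eta v)^2$. In particular,
$$V_{k+1}(x^+)\le V_k(x)+\|a\|_\infty|\lambda(\mu_{k+1})-\lambda(\mu_k)| .$$
Suppose that $\mu_0$ has full support and the limiting potential has minimum $-3\delta<0$. As in Theorem 4.1, a set of particles of positive mass eventually keeps $V_k\le-\delta$. Its mass grows by a factor at least $(1+2\eta\delta)^2$ at each step, which is impossible. Lemma 3.1 gives optimality.

Finally, $\mu_k\mapsto\mu_{k+1}$ is weak-$*$ continuous. Openness and (7) follow as in Theorem 4.2. ∎

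### 4.4. Case of Gaussian mixtures

Given $Y_1,\dots,Y_n\in\mathbb R^d$, let $a_i(x)=e^{-|x-Y_i|^2/2}$ and
$$\ell(\mu)=\mu(\mathbb R^d)-\frac1n\sum_{i=1}^n\log\langle\mu,a_i\rangle .$$
The minimisers have mass one and are the nonparametric maximum likelihood estimators. Lemma 2.2 holds on $\mathbb R^d$ with the same proof, for bounded test functions with bounded gradient. Since $\dot M_t=-\alpha(M_t-1)$, the flow preserves probability measures. It is the flow studied in [19].

**Theorem 4.4.** *For any data and any probability measure $\mu_0$ with support $\mathbb R^d$, the flow converges narrowly to a maximum likelihood estimator, and $\ell(\mu_t)-\min\ell=o(1/t)$.*

*Proof.* Identify $\mathbb R^d\cup\{\infty\}$ with $S^d$ by stereographic projection. The $a_i$ extend by zero to smooth tame functions. Proposition 3.3 therefore applies to the spherical dissipation $I_S$.

Along the flow, $\lambda_t$ is bounded, so $V_t\ge1/2$ outside a fixed ball. Outside that ball, the integrand of $I$ is at least $\alpha/4$ and that of $I_S$ is bounded. Inside it, the two metrics are comparable. Thus $I_S(\mu_t)\le CI(\mu_t)$, and (5) holds along the flow after multiplying $\varphi$ by a constant.

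The proof of Theorem 4.1 now gives (6), the rate, and a limit $\mu_\infty$ on $S^d$ with $\int V_{\mu_\infty}^2\,d\mu_\infty=0$. Since $V_{\mu_\infty}(\infty)=1$, the limit has no mass at infinity. The optimality step is unchanged, because $X_T$ is a homeomorphism of $\mathbb R^d$. ∎

### 4.5. Case of separable data

We turn to classification without weight decay, with the labels absorbed in the $a_i$. For $c\in(0,\infty)^m$, we use the rescaled features $c_ia_i$ in this subsection. Thus
$$(A\mu)_i=c_i\langle\mu,a_i\rangle,\qquad \ell(\mu)=\log\sum_ie^{-(A\mu)_i},\qquad \gamma(\mu)=\min_i\frac{(A\mu)_i}{\mu(K)}.$$
Up to a change of time, (2) is training with the exponential loss. Let $\gamma^\star$ be the maximum of the margin $\gamma$.

Let $\nu$ be a probability measure and $q$ a probability vector. We call $(\nu,q)$ a *critical pair of level $\gamma$* if
$$(A\nu)_i\ge\gamma\ \text{ for all } i,\qquad A^*q=\gamma\ \text{ and }\ \nabla A^*q=0\ \text{ on }\operatorname{supp}\nu .$$
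In that case $q\cdot A\nu=\gamma$, so $(A\nu)_i=\gamma$ whenever $q_i>0$.

**Lemma 4.5.** *For almost every $c$, critical pairs with the same positive level have the same $q$.*

*Proof.* By Carathéodory's theorem we may take $\nu=\sum_{j=1}^{m+1}p_j\delta_{x_j}$, with all $x_j$ in the original support. The set of exceptional $c$ is therefore tame.

If it is not null, it contains a ball on which we can select two critical pairs $(\nu,q)$ and $(\nu',q')$ of the same level $\gamma>0$, with $q\neq q'$. After shrinking the ball, all their parameters are $C^1$ functions of $c$. We differentiate
$$\gamma=\sum_{i,j}q_i\,c_i\,p_j\,a_i(x_j).$$

- The variation of the $x_j$ contributes nothing, since $\nabla A^*q(x_j)=0$.
- The variation of the $p_j$ contributes $\gamma\sum_jdp_j=0$.
- Where $q_i=0$ we have $dq_i=0$, because $q_i\geq 0$ on the ball. So the variation of $q$ contributes $\gamma\sum_idq_i=0$.

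What remains is $c_i\,\partial_{c_i}\gamma=q_i(A\nu)_i=q_i\gamma$. The same identity holds for $q'$, so $q=q'$, a contradiction. ∎

**Theorem 4.6.** *For almost every $c$, the following holds. If $\operatorname{supp}\mu_0=K$ and $\ell(\mu_{t_0})<0$ for some $t_0$, then $\gamma(\mu_t)\to\gamma^\star$.*

For $\sigma(w,\xi)=(w\cdot\xi)_+^2$, changing $c$ amounts to rescaling the inputs. By Fubini's theorem, the result then holds for almost every $(\xi_1,\dots,\xi_m)$. The condition at $t_0$ and the monotone quantity $S/M$ below are taken from the finite-width theory [11, 13].

*Proof.* Put $f=A\mu_t$, $S=-\ell(\mu_t)$, $q_t=-\lambda_t$ and $U_t=A^*q_t$. Then $q_t$ is a probability vector and $f_i=S-\log q_{t,i}$. Consequently
$$S\le\min_if_i\le q_t\cdot f\le S+\log m .$$
Define
$$J_t=\frac1{M_t}\int_K\Big(\alpha\big(U_t-q_t\cdot f/M_t\big)^2+|\nabla U_t|^2\Big)d\mu_t .$$
We have $\dot M_t=\alpha\,q_t\cdot f$ and $\dot S=\alpha(q_t\cdot f)^2/M_t+M_tJ_t$. For $t\ge t_0$, $S$ is positive, and so
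$$\frac d{dt}\frac S{M_t}=J_t+\alpha\frac{(q_t\cdot f)(q_t\cdot f-S)}{M_t^2}\ge J_t .$$
Thus $S/M_t$ increases to a limit $\gamma_\infty\in(0,\gamma^\star]$, and $J_t$ is integrable. Since $\dot M_t\ge\alpha S$, the mass tends to infinity. It follows that
$$\gamma(\mu_t)\to\gamma_\infty,\qquad q_t\cdot f/M_t\to\gamma_\infty,\qquad \log M_t=\alpha\gamma_\infty t+o(t). \tag{8}$$

Along any sequence $t\to\infty$ with $J_t\to0$, the cluster points of $(\mu_t/M_t,q_t)$ are critical pairs of level $\gamma_\infty$. By Lemma 4.5 they share one vector $q_\infty$. For each $\varepsilon>0$, $J_t$ is therefore bounded away from zero at large times in the set
$$E_\varepsilon=\{t:|q_t-q_\infty|>\varepsilon\}.$$
Hence $E_\varepsilon$ has finite Lebesgue measure.

Let $U=A^*q_\infty$. Integrating $U$ against a probability measure of maximal margin gives $\max U\ge\gamma^\star$. Suppose that $\gamma_\infty<\gamma^\star$, and choose an interval $[b,b']\subset(\gamma_\infty,\gamma^\star)$, with $b<b'$, containing no critical value of $U$. Along characteristics,
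$$\frac d{dt}U(X_t)\ge|\nabla U(X_t)|^2-C|q_t-q_\infty| .$$
For small $\varepsilon$, the right-hand side is non-negative when $U(X_t)\in[b,b']$ and $t\notin E_\varepsilon$. It is always at least $-2C$.

Choose $T$ with $2C\,|E_\varepsilon\cap[T,\infty)|<b'-b$. The particles with $U(X_T)>b'$ have positive mass, and they keep $U(X_t)>b$ at all later times. Since $\int_0^t|q_s-q_\infty|\,ds=o(t)$, we get $\log M_t\ge\alpha bt-o(t)$. This contradicts (8). ∎

## 5. A smooth counterexample

**Theorem 5.1.** *Let $\alpha>0$ and $K=S^3$. There are $C^\infty$ functions $\zeta:K\to\mathbb C$ and $P:K\to\mathbb R$, and a measure $\mu_0$ of full support, such that the flow of the coercive functional*
$$\ell(\mu)=\tfrac12|\langle\mu,\zeta\rangle|^2+\tfrac12(\mu(K)-2)^2+\langle\mu,P\rangle$$
*satisfies $\ell(\mu_t)\ge1$ for all $t$, whereas $\min\ell\le0$.*

Adding the same large constant to $P$ and to the target $2$ changes $\ell$ by a constant. The example is thus a least-squares problem with three observations and a positive regulariser, as in [5].

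In the construction, one atom follows an endless spiral, of the kind found in classical non-convergent gradient flows [1]. Its motion makes the certificate rotate. The rotation drives a travelling wave, which carries almost every other particle into a region where mass decays.

*Proof.* **Step 1: the features.** Use the coordinates
$$x=(\cos z\cos s\cos\theta,\ \cos z\cos s\sin\theta,\ \cos z\sin s,\ \sin z),\qquad |s|,|z|\le\pi/2,$$
in which the metric is $dz^2+\cos^2z\,(ds^2+\cos^2s\,d\theta^2)$. Let $\chi$ be a smooth even cutoff with values in $[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ near $\pm\pi/2$. Define the smooth non-negative function
$$h(\theta,s)=e^{-1/s}\big(\tfrac65+\sin(1/s-\theta)\big)\ \text{ for } s>0,\qquad h=0\ \text{ for } s\le0 .$$

Choose a smooth function $b$ on $[0,\pi/2]$ with $b(z)=z$ on $[0,\frac14]$, $b(\frac34)>0$ and $b=0$ on $[1,\frac\pi2]$. By making $b$ sufficiently negative near $\frac12$, we also arrange that
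$$G_0(z):=-\int_0^zb(\tau)\,d\tau\ge5\qquad\text{for } z\ge\tfrac34 .$$
Next choose a smooth $\beta\ge0$, compactly supported in $(\frac14,\frac34)$, such that $b+\beta/2\ge\delta$ on $[\frac14,\frac34]$ for some $\delta>0$. By the Riemann–Lebesgue lemma, there is $\kappa\ge1$ for which
$$G(z):=-\int_0^z\beta(\tau)e^{i\kappa\tau}d\tau\quad\text{ satisfies }\quad|G(\tfrac34)|\le1 .$$
Extend $G$ and $G_0$ evenly, and set
$$\zeta=\chi(z)\chi(s)e^{i\theta}+G(z),\qquad P=\chi(z)\chi(s)h(\theta,s)+G_0(z).$$
These functions are smooth on $S^3$. With $\Lambda=\langle\mu,\zeta\rangle$, the potential is
$$V_\mu=\operatorname{Re}(\bar\Lambda\zeta)+\mu(K)-2+P .$$
Two antipodal unit masses on the circle $s=z=0$ give $\ell=0$, so $\min\ell\le0$.

Let $\mu_0$ be the sum of the measure $\varepsilon e^{-1/x_4^2}dx$ and a unit atom at
$$z=0,\qquad s=1/u_0,\qquad \theta=\theta_0:=u_0+\tfrac54.$$
We shall first choose $u_0$ large, and then $\varepsilon$ small.

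**Step 2: the atom.** By evenness, the atom stays on $\{z=0\}$. Denote its mass by $r$ and its coordinates by $(\theta,s)$, with $\theta$ lifted to $\mathbb R$. Put $u=1/s$ and $v=u-\theta$, and let $\omega$ be the total mass of the other particles.

Then $\Lambda=re^{i\theta}+O(\omega)$, with a constant depending only on the features. Equations (3) become
$$\dot u=-u^4e^{-u}D(v),\qquad \dot\theta=\frac{e^{-u}\cos v+O(\omega)}{\cos^2s},\qquad \dot r=-\alpha r\big(2r-2+h+O(\omega)\big),$$
where $D(v)=\cos v-\sin v-\frac65$. We have $D(-\frac32)<-\frac1{10}$ and $D(-1)>\frac1{10}$. Also $0.07<\cos v<0.55$ on $[-\frac32,-1]$.

Let $[0,T^*)$ be the maximal interval on which
$$u>u_0-1,\qquad -\tfrac32<v<-1,\qquad |r-1|<\tfrac18,\qquad \omega<e^{-2u}. \tag{9}$$
It is non-empty for small $\varepsilon$. If $u_0$ is large, then on this interval
$$\tfrac1{20}e^{-u}\le\dot\theta\le e^{-u}<\delta,\qquad |\Lambda-e^{i\theta}|\le\tfrac14 . \tag{10}$$
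Since $\theta-u=-v$, this gives
$$\tfrac18\le\frac d{dt}e^{\theta}\le5. \tag{11}$$

The first three conditions in (9) remain strict at a finite $T^*$. Indeed, $\theta$ increases, so $u=\theta+v\ge u_0-\frac14$. For large $u_0$, the velocity $\dot v=-u^4e^{-u}D(v)-\dot\theta$ points strictly inwards at $v=-\frac32$ and $v=-1$. Likewise $\dot r$ points strictly inwards at $r=1\pm\frac18$.

We now fix $u_0$. The constants below do not depend on $\varepsilon$.

**Step 3: the other particles.** We work on $[0,T^*)$. By symmetry, consider a particle with initial latitude $z_0>0$. While $z\le1$, it obeys
$$\dot z=b(z)+\beta(z)\operatorname{Re}(\bar\Lambda e^{i\kappa z}).$$
The sets $\{z\ge\frac14\}$ and $\{z\ge\frac34\}$ are forward invariant. Since $\dot z=z$ below $\frac14$, the particle enters the first set by time $t_1=|\log z_0|$.

At the first time after $t_1$ at which $\theta=\kappa/4+2\pi k$ for some integer $k$, start the moving barrier
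$$\underline z(t)=\frac{\theta(t)-2\pi k}{\kappa}.$$
The particle is initially at or above it. Whenever $z=\underline z\in[\frac14,\frac34]$, we have $e^{i\kappa z}=e^{i\theta}$, so (10) gives
$$\dot z\ge b(z)+\beta(z)/2\ge\delta>\dot{\underline z}.$$
The particle therefore stays above the barrier until the barrier reaches $\frac34$.

From $t_1$ on, this requires $\theta$ to increase by at most $2\pi+\kappa$. By (11), that takes a time at most $8e^{2\pi+\kappa}(e^{\theta_0}+5t_1)$. Hence the particle lies in $\{z\ge\frac34\}$ at all times in $[\tau,T^*)$, where $\tau=C(1+|\log z_0|)$.

In this region $|\zeta|\le2$ and $P\ge5$, so
$$V_t\ge-\tfrac54\cdot2+\tfrac78-2+5>1.$$
Everywhere on $K$ we have $V_t\ge-C_1$ for some $C_1>0$. The weight of the particle thus satisfies
$$g_t\le\exp\big(\alpha(C_1+1)\tau-\alpha t\big)\le C_2\,z_0^{-C_2}\,e^{-\alpha t}.$$
Integrating against $\varepsilon e^{-1/x_4^2}dx$ gives $\omega(t)\le C_3\,\varepsilon\,e^{-\alpha t}$.

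**Step 4: conclusion.** By (11) and $u<\theta$, we have $e^{-2u}\ge(e^{\theta_0}+5t)^{-2}$. For small $\varepsilon$, it follows that $\omega\le\frac12e^{-2u}$ on $[0,T^*)$. The last condition in (9) cannot fail either, so $T^*=\infty$.

Finally, $\omega\to0$ and
$$\ell(\mu_t)=1+(r-1)^2+rh+O(\omega).$$
Since $\ell(\mu_t)$ is non-increasing, it is at least $1$ for all $t$. ∎

## 6. Open problems and perspectives

**Unbounded mass.** For least squares with signed outputs and no weight decay, Theorem 4.1 gives only an alternative. We have not excluded that the mass diverges while the loss stays above its infimum. The same difficulty is the reason for the condition at $t_0$ in Theorem 4.6.

**Other models.** Lemma 3.2 needs finitely many features, so general population losses are not covered. Neither are the partially 1-homogeneous networks of [5]. The plain ReLU violates (H1), and for it convergence to non-optimal points is known to occur at arbitrarily large width [3].

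**Diffuse initial measures.** The counterexample uses one atom. We do not know whether a smooth counterexample exists with a positive smooth initial density.

**Quantitative bounds.** The gap $\rho$ and the constants in (7) are not explicit. Estimating them for a given architecture would show how wide a network must be for exact global convergence.
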